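# BERKOVICH FLATIFICATORS AND GLOBAL FLATTENING

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $f\colon Y\to X$ be a map of analytic spaces over a complete non-archimedean field, and let $\mathcal F$ be a coherent sheaf on $Y$. We show that $\mathcal F$ has a universal flatificator along any compact subset of the fibre over any point $x$, rigid or not. It is defined on an affinoid domain containing $x$, and on a neighbourhood of $x$ when the compact set avoids the relative boundary. We then prove the non-archimedean form of Hironaka's global flattening theorem: if $f$ is proper, a canonical, locally finite sequence of blowing ups of $X$ makes the strict transform of $\mathcal F$ flat. In fact only the non-flat locus has to be proper, and $X$ need not be reduced, compact or strict. A Chow Lemma follows.

## 0. INTRODUCTION

Schoutens proved in [**19**] that a map of quasi-compact rigid analytic varieties has a universal flatificator near each rigid point of its image. This is the largest closed subvariety through the point over which the map is flat, and it keeps this property after base change. He also proved a Fibre Lemma: blowing up the flatificator makes the fibre smaller.

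To flatten a map one needs these results at all Berkovich points. The appendix of [**19**] asserts that a flatificator exists on a neighbourhood of any such point, but this is false; see **(2.7)**. The flattening theorem of Gardener and Schoutens [**9**] was likewise refuted by Lipshitz and Robinson [**14**]. Our first theorem gives the correct statement. Flatificators are defined in **(2.1)**.

**Theorem.** *Let $f\colon Y\to X$ be a map of $k$-analytic spaces, $\mathcal F$ a coherent sheaf on $Y$, $x$ any point of $X$, and $L$ a compact subset of $f^{-1}(x)$. Then $\mathcal F$ has a universal flatificator along $L$, defined on an affinoid domain $U$ containing $x$. If $X$ is good and $L\subset\operatorname{Int}(Y/X)$, then $U$ can be chosen to be a neighbourhood of $x$.*

*Proof.* See **(2.4)**.

An affinoid domain is a neighbourhood of each of its rigid points. So Schoutens's theorem is the case where $x$ is rigid, $\mathcal F=\mathcal O_Y$, and $L$ is the whole fibre. The Fibre Lemma also extends to all points; see **(3.1)**.

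A flatificator is only a germ, so it cannot serve as a global centre. The flattening theorems known for Berkovich spaces all localize the base. Ducros [**7**] treats arbitrary maps of compact spaces by alternating blowing ups and quasi-étale maps. Ferreira–Filoramo [**8**] obtains a local theorem for boundaryless maps, using blowing ups and inclusions of analytic domains. In the introduction of [**7**], Ducros poses the problem of finding an analogue of Hironaka's *global* theorem [**12**] for proper maps. Our second theorem solves it.

**Theorem.** *Let $f\colon Y\to X$ be a proper map of $k$-analytic spaces and $\mathcal F$ a coherent sheaf on $Y$. More generally, it suffices that the non-flat locus $Q$ of $\mathcal F$ lie in $\operatorname{Int}(Y/X)$ and be topologically proper over $X$. Then there is a canonical, locally finite sequence of blowing ups of $X$, with centres above $f(Q)$, under which the strict transform of $\mathcal F$ is flat. The sequence commutes with quasi-smooth base change. If $X$ is compact, its composition is a single blowing up.*

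*Proof.* See **(5.3)**.

Neither condition on $Q$ can be dropped; see **(2.7)**. We also obtain a global flatificator **(2.6)** and a Chow Lemma **(5.4)**.

Complex analytic flatificators along compact sets are due to Hironaka, Lejeune-Jalabert and Teissier [**13**]. As in [**12**], [**17**] and [**19**], we find the flatificator as the coefficient ideal of a presentation. The presentation comes from Hironaka division, in the manner of [**4**]; for division in Tate algebras over a field, see [**5**]. Functorial flattening of proper maps was proved by Rydh [**18**] for Noetherian stacks and by McQuillan [**16**] for Noetherian formal schemes. The latter bears on strict spaces over a discretely valued field, but general analytic spaces have no Noetherian formal models. Rydh's algorithm commutes with all flat base changes, which we do not claim for ours.

Our route from local to global differs from theirs. We extend only *truncations* of flatificators to global ideals (Section 4), and a valuation of finite rank shows that these suffice (Section 5). For an earlier use of valuations in flattening, see [**11**].

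**0.1. Notation and Terminology.** The field $k$ is complete non-archimedean, possibly trivially valued. Spaces are Hausdorff $k$-analytic spaces in the sense of [**3**]. In a base change $X'\to X$, the space $X'$ may be defined over a complete extension of $k$, and $\mathcal F_{X'}$ denotes the pull-back of $\mathcal F$ to $Y\times_XX'$. Stalks are taken on good spaces, for the ordinary topology.

For good spaces, $\mathcal F$ is *naively flat* at $y$ if $\mathcal F_y$ is flat over $\mathcal O_{X,f(y)}$. It is *flat* at $y$ if this persists after every good base change. Flatness is G-local, so it makes sense for all spaces [**6**, §4.1]. We write $Q=Q(\mathcal F)$ for the non-flat locus. We say that $\mathcal F$ is flat *over* $x$ if it is flat at all points of the fibre $Y_x$. We use the following standard facts.

(A) Local rings are Noetherian, and flat over the algebras of affinoid neighbourhoods. Restriction to an affinoid domain is flat. Ground field extension is faithfully flat on affinoid algebras and on local rings. Finite modules over an affinoid algebra are Banach, their submodules are closed, and linear maps between them are admissible [**2**], [**3**]. Completed ground field extension commutes with kernels of bounded linear maps [**10**].

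(B) The set $Q$ is Zariski closed [**6**, Theorem 10.3.2]. Flatness is preserved by base change and descends along flat base change. Quasi-smooth maps are flat, and a space quasi-smooth over a reduced space is reduced [**6**, Chapters 4, 5].

(C) Proper maps preserve coherence and Zariski closed sets [**6**, 1.3.23].

(D) Let $d_k(x)$ be the sum of the residual transcendence degree and the rational rank of $\mathcal H(x)$ over $k$. Then $\dim X=\sup_x d_k(x)$. If $X$ is good and reduced and $d_k(x)=\dim_xX$, then $\mathcal O_{X,x}$ is a field [**6**, Example 3.2.10]. Such points are dense.

(E) Over an affinoid space, blowing ups are analytifications of algebraic ones, and coherent sheaves on them are algebraic [**7**].

## 1. STANDARD PRESENTATIONS

**1.1. Definition.** Fix positive reals $r_1,\dots,r_n,w_1,\dots,w_m$, and let $\Lambda=\mathbb N^n\times\{1,\dots,m\}$. For $\lambda=(a,j)$ put $T^\lambda=T^ae_j$ and $r^\lambda=r^aw_j$. Order $\Lambda$ by total degree and then lexicographically. This order $\prec$ is invariant under translation by $\mathbb N^n$, and each element has finitely many predecessors.

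For a non-archimedean Banach ring $A$, let $E_A=A\{r^{-1}T\}^m$, with norm
$$\Big\|\sum g_\lambda T^\lambda\Big\|=\max_\lambda\|g_\lambda\|r^\lambda .$$
For $\Delta\subset\Lambda$, let $E_A^\Delta$ be the submodule of series supported in $\Delta$. If $A$ is a valued field and $g\neq0$, let $\exp g$ be the largest $\lambda$ at which the norm is attained. It is unchanged by scaling and by small perturbations.

Suppose that $A$ is affinoid and $P=E_A^\Delta$. By admissibility, for a finite $A$-module $N$ the module $N\otimes_AP$ consists of the corresponding series with coefficients in $N$. Hence $P$ is flat, and for an ideal $I$, the submodule $IP$ consists of the series with all coefficients in $I$. The *content* of a subset of $P$ is the ideal generated by the coefficients of its elements.

Let $V$ be affinoid over $X=\mathcal M(A)$, let $\mathcal F$ be coherent on $V$, and put $M=\mathcal F(V)$. A *standard presentation* with content $\mathfrak f$ is an exact sequence of Banach $A$-modules
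$$0\to H\to P=E_A^\Delta\to M\to0$$
with the following property. For every affinoid base change $A\to A'$, the map $E_{A'}^\Delta\to M\widehat\otimes_AA'$ is onto, and its kernel has content $\mathfrak fA'$. The presentation is *minimal at $x$* if $\mathfrak f$ vanishes at $x$. In that case $E^\Delta_{\mathcal H(x)}\cong M\widehat\otimes_A\mathcal H(x)$. A base change of a standard presentation is again standard.

**1.2. Lemma.** *Let $\lambda_1,\dots,\lambda_s\in\Lambda$. Write $\bigcup_i(\lambda_i+\mathbb N^n)$ as a disjoint union of sets $\lambda_i+D_i$ with $D_i\subset\mathbb N^n$, and let $\Delta$ be its complement. Let $\theta<1$. Suppose that $g_i\in E_A$ has coefficient $1$ at $\lambda_i$, and that*
$$\|g_{i\lambda}\|r^\lambda\le r^{\lambda_i}\quad(\lambda\prec\lambda_i),\qquad \|g_{i\lambda}\|r^\lambda\le\theta r^{\lambda_i}\quad(\lambda\succ\lambda_i).$$
*Then each $g\in E_A$ is uniquely of the form $\sum q_ig_i+\rho(g)$, with $q_i\in A\{r^{-1}T\}$ supported in $D_i$ and $\rho(g)\in E_A^\Delta$. The map $\rho$ is bounded and $A$-linear. The same holds, compatibly, after any bounded base change.*

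*Proof.* Give the module of tuples $(q_1,\dots,q_s,h)$, with $h\in E_A^\Delta$, the norm $\max(\|q_i\|r^{\lambda_i},\|h\|)$. Let $p_i$ be the sum of the terms of $g_i$ with $\lambda\preceq\lambda_i$.

On polynomial tuples, the map $(q,h)\mapsto\sum q_ip_i+h$ is contractive and unitriangular for $\prec$. By induction on $\lambda$, the preimage of $T^\lambda$ has norm at most $r^\lambda$. So this map extends to an isometric isomorphism onto $E_A$.

Replacing $p_i$ by $g_i$ changes it by an operator of norm at most $\theta$. The new map is therefore invertible, with bounded inverse. The map and its inverse both extend under completed base change. ∎

**1.3. Proposition.** *Let $Y\to X=\mathcal M(A)$ be a map of affinoid spaces, $\mathcal F$ a coherent sheaf on $Y$, and $x\in X$.*

(i) *There is an affinoid domain $U\ni x$ such that $\mathcal F(Y\times_XU)$ has a standard presentation minimal at $x$.*

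(ii) *If $y\in Y_x\cap\operatorname{Int}(Y/X)$, there are affinoid neighbourhoods $V$ of $y$ and $U$ of $x$ such that $\mathcal F(V\times_XU)$ has a standard presentation minimal at $x$.*

*Proof.* Write $\mathcal O(Y)$ as a quotient of $A\{R^{-1}T\}$. In case (ii) we may arrange that $|T_l(y)|<R_l$ for all $l$, by the definition of the relative interior [**2**, §2.5]. Present $\mathcal F(Y)$ as the quotient of $A\{R^{-1}T\}^m$ by finitely many relations.

Let $A_0\subset A$ be the countable subring generated by the coefficients of these relations, and let $N_0$ be their $A_0[T]$-span. Let $K_0\subset\mathcal H(x)$ be the fraction field of the image of $A_0$, and let $K$ be its closure.

In case (i), take $r=R$, all $w_j=1$, and $V=Y$. In case (ii), choose $r_l$ with $|T_l(y)|<r_l<R_l$, and choose $w_j$, so that all these numbers are multiplicatively independent modulo the countable group $|K_0^\times|$. Then let $V=\{|T_l|\le r_l\}\subset Y$. In both cases $\mathcal F(V)$ is the quotient of $E_A$ by the same relations. In case (ii), the non-zero terms of $g(x)$ have pairwise distinct norms, for every $g\in N_0$.

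The set $\Gamma=\{\exp g(x): g\in N_0,\ g(x)\ne0\}$ is stable under $\mathbb N^n$. By Dickson's Lemma there are $g_1,\dots,g_s\in N_0$ such that $\Gamma=\bigcup(\lambda_i+\mathbb N^n)$, where $\lambda_i=\exp g_i(x)$. Put $\Delta=\Lambda\setminus\Gamma$ and $c_i=g_{i\lambda_i}$. Choose $0<\varepsilon<\min|c_i(x)|$, and choose $0<\theta<1$ such that
$$|g_{i\lambda}(x)|r^\lambda<\theta|c_i(x)|r^{\lambda_i}\qquad(\lambda\succ\lambda_i).$$
Set $\theta_{i\lambda}=1$ for $\lambda\prec\lambda_i$ and $\theta_{i\lambda}=\theta$ for $\lambda\succ\lambda_i$.

All but finitely many pairs $(i,\lambda)$ satisfy $\|g_{i\lambda}\|r^\lambda\le\theta\varepsilon r^{\lambda_i}$. Define $U$ by the conditions $|c_i|\ge\varepsilon$ together with
$$|g_{i\lambda}/c_i|\,r^\lambda\le\theta_{i\lambda}r^{\lambda_i}$$
for the remaining pairs with $\lambda\neq\lambda_i$. Then $x\in U$. In case (ii) all these inequalities are strict at $x$, so $U$ is a neighbourhood of $x$. Give $\mathcal O(U)$ the residue norm attached to these inequalities. Then the $g_i/c_i$ satisfy the hypotheses of **(1.2)**.

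Let $\mathcal O(U)\to A'$ be an affinoid base change. The module of relations $N'\subset E_{A'}$ is the closure of the $A'$-span of $N_0$, and it contains the $g_i$. Hence $E^\Delta_{A'}\to E_{A'}/N'$ is onto, with kernel $\rho(N')$. Since ideals are closed, this kernel has content $\mathfrak fA'$, where $\mathfrak f\subset\mathcal O(U)$ is the content of $\rho(N_0)$. So the presentation is standard.

It remains to prove minimality. Let $g\in N_0$. The division of $g(x)$ can be carried out over $K$, so $\rho(g)(x)$ is a limit of elements of $K_0\cdot N_0(x)$. If it were non-zero, its exponent would lie in $\Gamma$. Since it is supported in $\Delta$, it is zero. ∎

## 2. BERKOVICH FLATIFICATORS

**2.1. Definition.** Let $L\subset Y_x$ be compact. If $X'\to X$ maps $x'$ to $x$, write $L'$ for the preimage of $L$ in $Y_{x'}$.

A *universal flatificator* of $\mathcal F$ along $L$ is a closed subspace $Z\ni x$ of an affinoid domain $U\subset X$ with the following property. For every affinoid base change $X'\to U$ and every $x'$ above $x$, the sheaf $\mathcal F_{X'}$ is flat at all points of $L'$ if and only if $X'\to U$ factors through $Z$ near $x'$.

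Two flatificators agree on some affinoid domain containing $x$. Taking $X'=Z$ and using (B), we see that $\mathcal F_Z$ is flat on a neighbourhood of $L$. If $Y$ is compact and $L=Y_x$, then $\mathcal F_Z$ is flat everywhere once $U$ is replaced by a smaller neighbourhood of $x$ in $U$. This recovers the notion used in [**19**].

**2.2. Proposition.** *Let $V\to X=\mathcal M(A)$ be a map of affinoid spaces. Suppose that $M=\mathcal F(V)$ has a standard presentation with content $\mathfrak f$, minimal at $x$. The following are equivalent.*

(a) $\mathfrak f\mathcal O_{X,x}=0$.

(b) *$\mathcal F$ is flat at all points of $V_x$.*

(c) *$\mathcal F$ is naively flat at all points of $V_x$.*

*Proof.* Assume (a), and shrink $X$ so that $\mathfrak f=0$. After any affinoid base change $X'=\mathcal M(A')$, the module of sections is $E^\Delta_{A'}$, which is $A'$-flat. So each stalk of $\mathcal F_{X'}$ over a point $x'$ is flat over $A'$. For the same reason it is flat over the algebra of every affinoid neighbourhood of $x'$, hence over $\mathcal O_{X',x'}$. This proves (b), which implies (c).

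Assume (c). The kernel of $\mathfrak f\otimes_AM\to M$ is a finite $\mathcal O(V)$-module whose support misses $V_x$. The image of this support in $X$ is compact. After shrinking $X$ to an affinoid neighbourhood of $x$, we therefore have $\operatorname{Tor}_1^A(M,A/\mathfrak f)=0$. Hence
$$H=H\cap\mathfrak fP=\mathfrak fH\subset\mathfrak f^2P .$$
So $\mathfrak f=\mathfrak f^2$, and (a) follows from Nakayama's Lemma. ∎

**2.3. Lemma.** *Let $X$ and $Y$ be affinoid, and let $L\subset Y_x$ be compact. There is a closed set $S\subset Y_x$, disjoint from $L$, with the following property. Let $X'\to X$ be an affinoid base change, defined over $k'$, and let $x'$ be a $k'$-rational point above $x$. If $\mathcal F_{X'}$ is flat at all points of $L'$, then it is naively flat at every point of $Y_{x'}$ not above $S$.*

*Proof.* Let $M(x)$ be the module of sections of the restriction of $\mathcal F$ to $Y_x$. Let $N\subset M(x)$ consist of the sections vanishing near $L$. Since $N$ is finitely generated, its support $S$ misses $L$.

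Let $\mathfrak n$ be the maximal ideal of $x'$, and let $M'$ be the module of sections of $\mathcal F_{X'}$. Put
$$K_e=\ker\big(\mathfrak n^e/\mathfrak n^{e+1}\otimes_{k'}M'/\mathfrak nM'\to\mathfrak n^eM'/\mathfrak n^{e+1}M'\big).$$
This is a submodule of a finite sum of copies of $M(x)\widehat\otimes k'$. By the local criterion [**15**, Theorem 22.3], naive flatness at a point of $Y_{x'}$ means that all $K_e$ vanish there.

So the support of $K_e$ misses $L'$. By compactness, it misses the preimage of some neighbourhood $W_1\cup\dots\cup W_q$ of $L$ in $Y_x$, with the $W_i$ affinoid. The kernel of the restriction of $M(x)$ to the $W_i$ is contained in $N$. By (A), $K_e$ therefore lies in a sum of copies of $N\widehat\otimes k'$. Hence it is supported above $S$. ∎

**2.4. Theorem.** *For every $f\colon Y\to X$, every coherent $\mathcal F$, every $x\in X$ and every compact $L\subset Y_x$, there is a universal flatificator along $L$, defined on an affinoid domain $U\ni x$. If $X$ is good and $L\subset\operatorname{Int}(Y/X)$, then $U$ can be chosen to be a neighbourhood of $x$.*

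*Proof.* Replace $X$ by an affinoid domain containing $x$, which we take to be a neighbourhood in the second case. Write $L$ as a finite union of compact sets, each contained in an affinoid domain of $Y$. In the second case $Y$ is good near $L$, and we take each piece in the interior of its domain. The intersection of flatificators along the pieces is a flatificator along $L$. So we may assume that $Y$ is affinoid.

Let $S$ be as in **(2.3)**. Apply **(1.3)** to small affinoid neighbourhoods of the points of $L$. We obtain finitely many affinoid domains $V_\alpha$ which cover $L$ and miss $S$. Over a common $U$ of the required kind, they have standard presentations minimal at $x$, with contents $\mathfrak f_\alpha$. Let $Z$ be defined by $\mathfrak f=\sum\mathfrak f_\alpha$.

If $\mathfrak f\mathcal O_{X',x'}=0$, then $\mathcal F_{X'}$ is flat along $L'$ by **(2.2)**.

Conversely, suppose that $\mathcal F_{X'}$ is flat along $L'$. To prove that $\mathfrak f\mathcal O_{X',x'}=0$ we may, by (A), extend the ground field and assume that $x'$ is rational. By **(2.3)**, $\mathcal F_{X'}$ is naively flat on the fibre of each $V_\alpha$ over $x'$. By **(2.2)**, each $\mathfrak f_\alpha\mathcal O_{X',x'}$ is zero. ∎

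We say that $\mathcal F$ has *proper non-flat locus* if $Q\subset\operatorname{Int}(Y/X)$ and $Q\to X$ is topologically proper. This holds whenever $f$ is proper, and it is stable under base change. It implies that every closed subspace of $Y$ supported in $Q$ is proper over $X$. When studying such a sheaf we may replace $Y$ by $\operatorname{Int}(Y/X)$, which is good if $X$ is.

**2.5. Corollary.** *Let $X$ be good, let $\mathcal F$ have proper non-flat locus, and let $x\in X$. There are an affinoid neighbourhood $U$ of $x$ and an ideal $\mathfrak f\subset\mathcal O(U)$, vanishing at $x$, with the following property. For every affinoid base change $X'\to U$ and every $x'$ above any point of $V(\mathfrak f)$, these are equivalent:*

(a) $\mathfrak f\mathcal O_{X',x'}=0$;

(b) *$\mathcal F_{X'}$ is flat over $x'$;*

(c) *$\mathcal F_{X'}$ is naively flat at all points above $x'$.*

*Moreover, $\mathfrak f/\mathfrak f^2$ is supported in $f(Q)$.*

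*Proof.* By **(1.3.ii)**, there are finitely many affinoid domains $V_\alpha$ whose interiors cover $Q\cap Y_x$, with standard presentations minimal at $x$ over a neighbourhood $U$. By topological properness they cover $Q\cap f^{-1}(U)$ once $U$ is small enough. Put $\mathfrak f=\sum\mathfrak f_\alpha$ and apply **(2.2)**.

At a point of $U\setminus f(Q)$, the stalk of $\mathfrak f$ is either the unit ideal or, by the equivalence just proved, zero. This gives the last assertion. ∎

We write $\mathfrak f_x=\mathfrak f\mathcal O_{X,x}$. This ideal is determined by its universal property and commutes with base change.

**2.6. Corollary.** *Let $X$ be good and let $\mathcal F$ have proper non-flat locus. There is a bijective monomorphism of $k$-analytic spaces $X^\flat\to X$ such that a base change $X'\to X$ factors through $X^\flat$ if and only if $\mathcal F_{X'}$ is flat.*

*Proof.* For each $x$, let $Z_x$ be the part of $V(\mathfrak f)$ in the interior of $U$, with the notation of **(2.5)**. Then $\mathcal F_{Z_x}$ is flat. If $\mathcal F_{X'}$ is flat, **(2.5)** shows that $X'\times_XZ_x\to X'$ is an open immersion, and these open subspaces cover $X'$. In particular $Z_x\times_XZ_z$ is open in both factors. Gluing the $Z_x$ along these open subspaces gives $X^\flat$. ∎

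**2.7. Example.** The following example is Temkin's [**6**, §4.4]; compare [**14**]. Let $\varphi$ converge on the closed disc $Y$ of radius $r$ and on no larger disc. Let $f=(\mathrm{id},\varphi)\colon Y\to X=\mathbb A^2$, and let $x$ be the image of the Gauss point. Then $f$ is nowhere flat, and it is shown there that $\mathcal O_{X,x}$ is a field.

A flatificator on a neighbourhood of $x$ would have zero ideal at $x$, which would make $f$ flat over $x$. So the interior hypothesis in **(2.4)** is needed.

Moreover, a locally finite sequence of blowing ups of $X$ with nowhere dense centres is an isomorphism near $x$. It therefore cannot flatten $f$, although $Y$ is compact. Nor can it flatten the restriction of $f$ to the open disc, which is boundaryless, because $x$ lies in the closure of its image. So both parts of the definition of a proper non-flat locus are needed.

## 3. FIBRE LEMMA

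**3.1. Lemma (Fibre Lemma).** *Let $\mathfrak f$ be the ideal constructed in **(2.4)** or **(2.5)**. Let $X'\to U$ be an affinoid base change, and let $x'$ lie above $x$. Suppose that $\mathfrak f\mathcal O_{X',x'}$ is generated by a non zero-divisor $t$. Let $\mathcal F'$ be a coherent quotient of $\mathcal F_{X'}$ on which $t$ acts injectively at all points above $x'$. Then the restriction of $\mathcal F_{X'}\to\mathcal F'$ to the fibre $Y_{x'}$ is not injective.*

*Proof.* The ideal $\mathfrak f\mathcal O_{X',x'}$ is principal, so a single coefficient generates it. We may thus assume that $t$ is a coefficient of an element $h$ in the kernel of one of the presentations $P'\to M'$ over $X'=\mathcal M(A')$. After shrinking $X'$, we have $\mathfrak fA'=tA'$, and $t$ is a non zero-divisor in $A'$.

Then $h=th'$ for some $h'\in P'$, one of whose coefficients is $1$. The image $s$ of $h'$ in $M'$ is killed by $t$, so it maps to zero in $\mathcal F'$ along the fibre. But $s$ is non-zero on the fibre, because the presentation is minimal at $x'$. ∎

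## 4. GLOBAL CENTRES

**4.1. Definition.** Let $\mathcal F$ have proper non-flat locus, with $X$ arbitrary. Let $B\subset X$ be a reduced closed subspace, with ideal $\mathfrak b$. We define coherent ideals $\mathfrak j_e=\mathfrak j_e(\mathcal F,B)$ on $X$ by recursion, starting from $\mathfrak j_1=\mathfrak b$.

Given $\mathfrak j_e$, let $\mathcal G=\mathfrak j_e/\mathfrak b\mathfrak j_e$, a coherent $\mathcal O_B$-module, and put
$$\mathcal K=\ker\big(f^*\mathcal G\otimes\mathcal F\to\mathfrak j_e\mathcal F/\mathfrak b\mathfrak j_e\mathcal F\big).$$
This sheaf is supported in $Q$. Write $(\cdot)^\vee$ for the $\mathcal O_B$-dual. By (C), the map
$$\mathcal G^\vee\to f_*\mathcal Hom(\mathcal K,\mathcal F/\mathfrak b\mathcal F),\qquad\ell\mapsto(\ell\otimes1)|_{\mathcal K},$$
is a map of coherent sheaves. Let $\mathcal N$ be its kernel, and define $\mathfrak j_{e+1}$ by
$$\mathfrak j_{e+1}/\mathfrak b\mathfrak j_e=\ker(\mathcal G\to\mathcal N^\vee).$$

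We have $\mathfrak b^e\subset\mathfrak j_e\subset\mathfrak b$, so the zero set of $\mathfrak j_e$ is $B$. The construction commutes with restriction to analytic domains of $X$.

**4.2. Proposition.** *If $X$ is good, $x\in B$, and $\mathcal O_{B,x}$ is a field, then*
$$(\mathfrak j_e)_x=\mathfrak f_x+\mathfrak b_x^e\qquad(e\ge1).$$

*Proof.* Put $R=\mathcal O_{X,x}$. Its maximal ideal is $\mathfrak m=\mathfrak b_x$, so the case $e=1$ is clear. Assume that $J=(\mathfrak j_e)_x$ equals $\mathfrak f_x+\mathfrak m^e$, and let $J'$ be an ideal with $\mathfrak mJ\subset J'\subset J$.

By **(2.5)**, we have $\mathfrak f_x\subset J'$ if and only if $\mathcal F_y/J'\mathcal F_y$ is flat over $R/J'$ for all $y\in Y_x$. We know that $\mathcal F_y/J\mathcal F_y$ is flat over $R/J$, and $J/J'$ has square zero. By [**15**, Theorem 22.3], the condition is therefore that the maps
$$(J/J')\otimes_R\mathcal F_y\to J\mathcal F_y/J'\mathcal F_y$$
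be injective. The kernel of this map is the image of $\mathcal K_y$. So the condition says that $\ell\otimes1$ kills $\mathcal K_y$ for every $y\in Y_x$ and every $R/\mathfrak m$-linear form $\ell$ on $J/J'$.

The map $Q\to X$ is closed. Hence a section of $\mathcal Hom(\mathcal K,\mathcal F/\mathfrak b\mathcal F)$ which vanishes at all points of $Y_x$ vanishes above a neighbourhood of $x$. The condition thus reads $(J/J')^\vee\subset\mathcal N_x$, that is, $(\mathfrak j_{e+1})_x\subset J'$.

Comparing the least admissible $J'$ in the two descriptions gives
$$(\mathfrak j_{e+1})_x=\mathfrak f_x+\mathfrak mJ=\mathfrak f_x+\mathfrak m^{e+1}.\qquad∎$$

**4.3. Corollary.** *The ideals $\mathfrak j_e$ commute with quasi-smooth base change $X'\to X$.*

*Proof.* We may assume that $X$ and $X'$ are affinoid. The subspace $B'=B\times_XX'$ is reduced. Suppose the claim holds for $e$. Then $\mathfrak j_{e+1}(\mathcal F,B)\mathcal O_{X'}$ and $\mathfrak j_{e+1}(\mathcal F_{X'},B')$ define two submodules of the pull-back of $\mathcal G$. Both quotients embed in free $\mathcal O_{B'}$-modules, by construction and by flatness of $X'\to X$.

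It therefore suffices to compare the two submodules at the dense set of points $x'$ where $\mathcal O_{B',x'}$ is a field. If $x$ is the image of such a point, then $\mathcal O_{B,x}$ is a field by faithful flatness. Now apply **(4.2)** at $x$ and at $x'$. ∎

## 5. GLOBAL FLATTENING

**5.1. Definition.** Let $\mathcal F$ have proper non-flat locus, and put $\Sigma=f(Q)$. We construct spaces $X_n$ and coherent sheaves $\mathcal F_n$ on $Y\times_XX_n$, with proper non-flat loci $Q_n$. Start with $X_0=X$ and $\mathcal F_0=\mathcal F$.

Suppose these are defined up to $n$. For $i\le n$, let $B_{i,n}$ be the image of $Q_n$ in $X_i$. It is Zariski closed by (C). Give it the reduced structure, with ideal $\mathfrak b_{i,n}$. Pull all ideals back to $X_n$, and set
$$\mathfrak c_n=\prod_{j=0}^n\mathfrak j_{n+1}(\mathcal F_j,B_{j,n})\cdot\prod_{0\le i\le j\le n}\ \prod_{l=1}^{n+1}\big(\mathfrak b_{i,n}+\mathfrak b_{j,n}^{\,l}\big).$$
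Let $X_{n+1}\to X_n$ be the blowing up of $\mathfrak c_n$. Let $\mathcal F_{n+1}$ be the strict transform of $\mathcal F_n$, that is, its pull-back modulo the sections killed by a power of $\mathfrak c_n$.

Wherever the pull-back of $\mathcal F_n$ is flat, it has no such sections. Hence $Q_{n+1}$ maps into $Q_n$, so $\mathcal F_{n+1}$ has proper non-flat locus and the construction continues. We note the following consequences.

1. The zero set of $\mathfrak c_n$ is the preimage of $B_{0,n}\subset\Sigma$.
2. Each factor of $\mathfrak c_n$ becomes invertible on $X_{n+1}$. In particular, so does $\mathfrak b_{i,n}$.
3. Invertible ideals remain invertible under blowing up. So for $n\ge1$, the ideal $\mathfrak b_{0,0}$ of $\Sigma$ is invertible on $X_n$.
4. For $j\le n$, the surjection $(\mathcal F_j)_{X_n}\to\mathcal F_n$ has kernel supported above $Q$. It is an isomorphism wherever its source is flat.
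5. By (B) and **(4.3)**, the construction commutes with quasi-smooth base change. In particular it commutes with restriction to analytic domains.

**5.2. Proposition.** *If $X$ is affinoid, then $Q_n=\emptyset$ for large $n$.*

*Proof.* Suppose that no $Q_n$ is empty.

*Step 1: a sequence of points.* For fixed $i$, the $B_{i,n}$ form a decreasing sequence of non-empty Zariski closed subsets of the compact space $X_i$. It is stationary. Call its final value $B_i$, with ideal $\mathfrak b_i$. Each $B_{i+1}$ maps onto $B_i$.

The dimensions of the $B_i$ are non-decreasing and bounded by $\dim X$. So they have a constant value $d$ for $i\ge i_0$. Choose $x_{i_0}\in B_{i_0}$ with $d_k(x_{i_0})=d$, and extend it to a compatible sequence of points $x_i\in B_i$. For $i\ge i_0$ we have $d_k(x_i)=d$, so $\mathcal O_{B_i,x_i}$ is a field by (D). Since $B_i\subset B_{i,i}$, no $\mathcal F_i$ is flat over $x_i$.

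*Step 2: the fibres stabilize.* Let $\Omega$ be the completion of $\bigcup_n\mathcal H(x_n)$. The pull-backs of the $\mathcal F_n$ to $Y_{x_0}\widehat\otimes\Omega$ are successive quotients of one coherent sheaf. The kernels form an increasing chain of coherent subsheaves, supported in the compact preimage of $Q$. This chain is stationary. By (A), there is therefore $j_0$ such that

$$(*)\qquad(\mathcal F_j)_{X_n}\to\mathcal F_n\ \text{ is an isomorphism on the fibre over }x_n\quad(n\ge j\ge j_0).$$

*Step 3: the ideals $\mathfrak b_i$ become comparable.* By (E), the $X_i$ are analytifications of a tower of blowing ups of $\operatorname{Spec}\mathcal O(X)$, and all our global ideals are algebraic. Let $R_i$ be the algebraic local ring at the image of $x_i$, and let $R=\varinjlim R_i$.

Let $t$ generate $\mathfrak b_{0,0}R_1$. It is a non zero-divisor in every $R_i$ with $i\ge1$, hence in $R$. Choose a minimal prime $\mathfrak p$ of $R$; it does not contain $t$. The blowing ups are isomorphisms where $t\ne0$. So $R/\mathfrak p$ has the same fraction field as the Noetherian local domain $R_0/(\mathfrak p\cap R_0)$.

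Choose a valuation $v$ of this field dominating $R/\mathfrak p$. It has finite rank, by Abhyankar's inequality [**1**]. The values $v_i=v(\mathfrak b_i)$ satisfy
$$0<v_{i+1}\le v_i\le v(t)<\infty .$$
Hence the convex subgroups they generate are eventually constant. Fix $i\ge i_0$ beyond which they are constant. Then fix $j\ge\max(i,j_0)$ so large that $B_{i,j}=B_i$. Finally, choose $l\ge1$ with $lv_j>v_i$.

For all large $n$, we have $\mathfrak b_{i,n}=\mathfrak b_i$ and $\mathfrak b_{j,n}=\mathfrak b_j$, and the ideal $\mathfrak b_i+\mathfrak b_j^l$ is a factor of $\mathfrak c_n$. It is therefore principal in the local ring $R_{n+1}$, generated by an element of one of the two summands. Comparing values shows that this summand is $\mathfrak b_i$. Thus
$$\mathfrak b_j^lR_{n+1}\subset\mathfrak b_iR_{n+1}\qquad(n\gg0).\tag{1}$$

*Step 4: a truncation suffices.* Let $\mathfrak f\subset\mathcal O_{X_j,x_j}$ be the ideal of the flatificator of $\mathcal F_j$. The set $Q_j$ lies above $B_i$. By the last assertion of **(2.5)**, there is $\nu\geq1$ such that
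$$\mathfrak b_i^\nu\mathfrak f\subset\mathfrak f^2.\tag{2}$$

Take $n$ as in (1), with $n+1\ge l(\nu+1)$, and put $\mathcal O=\mathcal O_{X_{n+1},x_{n+1}}$. By **(4.2)**, the factor $\mathfrak j_{n+1}(\mathcal F_j,B_j)$ of $\mathfrak c_n$ generates the ideal $(\mathfrak f+\mathfrak b_j^{n+1})\mathcal O$. This ideal is therefore invertible, and it equals one of its two summands.

*Case 1.* It equals $\mathfrak f\mathcal O$. Its generator divides a generator of $\mathfrak c_n\mathcal O$, so it acts injectively on $\mathcal F_{n+1}$ above $x_{n+1}$. The Fibre Lemma **(3.1)** then contradicts $(*)$.

*Case 2.* It equals $\mathfrak b_j^{n+1}\mathcal O$. Then $\mathfrak f\mathcal O\subset\mathfrak b_i^{\nu+1}\mathcal O$ by (1). Using (2), we get
$$\mathfrak b_i^\nu\mathfrak f\,\mathcal O\subset\mathfrak f^2\mathcal O\subset\mathfrak b_i\cdot\mathfrak b_i^\nu\mathfrak f\,\mathcal O .$$
By Nakayama's Lemma, $\mathfrak b_i^\nu\mathfrak f\mathcal O=0$. Since $\mathfrak b_i\mathcal O$ is invertible, $\mathfrak f\mathcal O=0$. By **(2.5)**, the pull-back of $\mathcal F_j$ is flat over $x_{n+1}$, and so it coincides there with $\mathcal F_{n+1}$. Hence $\mathcal F_{n+1}$ is flat over $x_{n+1}$, contrary to Step 1. ∎

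**5.3. Theorem.** *Let $f\colon Y\to X$ be a map of $k$-analytic spaces, and let $\mathcal F$ be a coherent sheaf on $Y$ with proper non-flat locus $Q$. Put $\Sigma=f(Q)$. Over any compact subset of $X$, only finitely many of the centres in **(5.1)** are non-empty. Their composition $\pi\colon\tilde X\to X$ has the following properties.*

(i) *The map $\pi$ is proper and is an isomorphism over $X\setminus\Sigma$. The set $\pi^{-1}(\Sigma)$ is the support of an effective Cartier divisor.*

(ii) *The quotient of $\mathcal F_{\tilde X}$ by the sections supported above $\Sigma$ is flat over $\tilde X$.*

(iii) *The sequence commutes with quasi-smooth base change.*

(iv) *If $X$ is reduced, then $\Sigma$ is nowhere dense and $\pi$ is surjective.*

(v) *If $X$ is compact, then $\pi$ is the blowing up of one coherent ideal with zero set $\Sigma$.*

*Proof.* A compact set is covered by finitely many affinoid domains. By **(5.2)**, it therefore misses $B_{0,n}$ for large $n$. So the increasing open sets $X\setminus B_{0,n}$ exhaust $X$. Over $X\setminus B_{0,n}$, the sheaf $\mathcal F_n$ is flat and all later blowing ups are isomorphisms. The preimages of these open sets in the $X_n$ glue to a space $\tilde X$, carrying a flat quotient $\tilde{\mathcal F}$ of $\mathcal F_{\tilde X}$.

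Assertions (i) and (iii) follow from **(5.1)**. The kernel of $\mathcal F_{\tilde X}\to\tilde{\mathcal F}$ is supported above $\Sigma$. A flat sheaf has no non-zero sections supported above a Cartier divisor, so (ii) holds.

For (iv), we may assume that $X$ is affinoid. If $\mathcal O_{X,x}$ is a field, then $\mathfrak f_x=0$, so $x\notin\Sigma$. Such points are dense by (D). The image of $\pi$ is closed and contains $X\setminus\Sigma$.

For (v), we use the usual argument for composing blowing ups. Suppose that $p\colon X_n\to X$ is the blowing up of an ideal $\mathcal I$ with zero set $\Sigma$; this holds for $n=1$. Apply (E) and Serre's theorems over finitely many affinoid domains. For large $m$, they show that
$$\mathcal J=p_*(\mathfrak c_n\mathcal I^m\mathcal O_{X_n})\subset p_*(\mathcal I^m\mathcal O_{X_n})=\mathcal I^m$$
is a coherent ideal with $\mathcal J\mathcal O_{X_n}=\mathfrak c_n\mathcal I^m\mathcal O_{X_n}$. Then $X_{n+1}$ is the blowing up of $\mathcal I\mathcal J$, whose zero set is again $\Sigma$. ∎

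**5.4. Corollary (Chow Lemma).** *Let $f\colon Y\to X$ be a proper map with $X$ compact. Suppose that $f$ is an isomorphism over a Zariski open subset $W$. Then there is a blowing up $\tilde X\to X$, with centre disjoint from $W$, which factors through $f$.*

*Proof.* Blow up $X\setminus W$, and then apply **(5.3)** to the structure sheaf of the base change of $Y$. As in (v), the composition $\tilde X\to X$ is a single blowing up with centre disjoint from $W$.

We obtain a closed subspace $\tilde Y\subset Y\times_X\tilde X$ which is proper and flat over $\tilde X$, and is an isomorphism over $W$. The complement of $W$ supports a Cartier divisor in $\tilde X$, and by flatness also in $\tilde Y$. So $W$ is dense in both. It follows that $\dim_y\tilde Y\le\dim_z\tilde X$ whenever $y$ maps to $z$.

For a flat map, $\dim_y\tilde Y=\dim_z\tilde X+\dim_y\tilde Y_z$ [**6**, §4.5]. Hence the fibres are zero-dimensional. Being proper, $\tilde Y\to\tilde X$ is then finite. It is flat of degree one, so it is an isomorphism. The required factorization is $\tilde X\cong\tilde Y\to Y$. ∎
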